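\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\re}{\textup{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\baselineskip=17pt

\title[The prime number race and short relations among zeros]{The Shanks--R\'enyi prime number race and short linear relations among zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Generalized Riemann Hypothesis, we determine how much linear independence of zeros is needed in the Shanks--R\'enyi race. If no large ordinate $\gamma$ occurs in an integer relation of length at most $\gamma/(\log\gamma)^{3-\eps}$, then every ordering in every race modulo $q$ has a positive logarithmic density. This hypothesis is compatible with all the ordinates being rational. The exponent $3$ is optimal: for any three classes to any modulus, we construct a configuration of zeros on the critical line that satisfies the hypothesis with exponent $3+\eps$ and excludes one of the six orderings. This solves a problem raised by Martin and Ng. For the race with all $\phi(q)$ contestants and $q$ large, the absence of relations of length at most $q^{15}$ among the low zeros forces all orderings to occur. On the other hand, moving each zero by at most $q^{-c}$ can exclude almost all orderings while leaving no relation of length at most $q^{1-\eps}$.
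\end{abstract}

\subjclass[2010]{Primary 11N13; Secondary 11M26, 42A55}
\keywords{The Shanks--R\'enyi race problem, zeros of Dirichlet $L$-functions, linear independence, barriers.}

\maketitle

\section{Introduction}

Let $q\geq 3$, and let $\pi(x;q,a)$ count the primes $p\leq x$ in the class $a\bmod q$. The Shanks--R\'enyi problem \cite{KT} asks whether, for any distinct reduced classes $a_1,\dots,a_r$, the inequalities
\begin{equation}\label{race}
\pi(x;q,a_1)>\pi(x;q,a_2)>\dots>\pi(x;q,a_r)
\end{equation}
have arbitrarily large solutions. Rubinstein and Sarnak \cite{RS} showed that the solutions have a positive logarithmic density $\delta_{q;a_1,\dots,a_r}$, provided that the $L$-functions of the nonprincipal characters modulo $q$ satisfy two hypotheses:
\begin{itemize}
\item GRH: their nontrivial zeros lie on the line $\re(s)=1/2$.
\item LI: the nonnegative ordinates of these zeros are linearly independent over $\mathbb{Q}$.
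\end{itemize}
Under the same hypotheses, Lamzouri \cite{La} estimated the densities when $r$ grows with $q$. The range in which they are all asymptotic to $1/r!$ was later shown to end at $r=(\log q)^{1+o(1)}$ by Harper and Lamzouri \cite{HL} and by Ford, Harper and Lamzouri \cite{FHL}.

The role of GRH was explained by Ford and Konyagin \cite{FK}. For any three classes they found a \emph{barrier}, that is, a hypothetical set of zeros off the critical line which prevents one of the six orderings. The role of LI has been less clear. Kaczorowski \cite{Ka} proved under GRH alone that the class $1$ is first, and also last, on sets of positive lower density. For two contestants, the method of Ingham \cite{In}, as refined by Diamond \cite{Di} and Grosswald \cite{Gr}, only requires the absence of certain relations with bounded coefficients. For general races, Martin and Ng \cite{MN} obtained positive densities when each character has sufficiently many \emph{self-sufficient} ordinates, meaning ordinates outside the rational span of all the others. Devin \cite{De} weakened their condition for the existence of the densities. Martin and Ng also raised the problem of constructing a configuration of zeros which satisfies GRH and prevents some ordering from having positive density.

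In this paper we solve that problem, and we locate the point at which such configurations cease to exist. The relevant quantity is the length of the relations among the zeros. Let $\cZ(\chi)$ be the multiset of positive ordinates of the zeros of $L(s,\chi)$, and let $\cZ$ be the disjoint union of these multisets over $\chi\neq\chi_0$. A \emph{relation} is an identity $\sum_{\gamma\in\cZ}n_\gamma\gamma=0$ with integer coefficients, finitely many of them nonzero. Its \emph{length} is $\sum|n_\gamma|$. We write $\ell(\gamma)$ for the least length of a relation with $n_\gamma\neq0$. Thus $\ell(\gamma)=2$ for a repeated ordinate, and $\ell(\gamma)=\infty$ exactly when $\gamma$ is self-sufficient.

\begin{thm}\label{T1}
Assume GRH, and let $q\geq3$ and $\eps>0$. Suppose that
\begin{equation}\label{hyp}
\ell(\gamma)>\frac{\gamma}{(\log\gamma)^{3-\eps}}
\end{equation}
for all but finitely many $\gamma\in\cZ$. Then $\delta_{q;a_1,\dots,a_r}$ exists and is positive for all $2\leq r\leq\phi(q)$ and all distinct reduced classes $a_1,\dots,a_r$.
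\end{thm}

No two ordinates are required to be independent over $\mathbb{Q}$: we shall see that \eqref{hyp} is compatible with all of them being rational. For the positivity of the lower densities, it is enough that \eqref{hyp} hold for a positive proportion of the zeros of each character. This follows from Proposition \ref{support} below, which also contains the full support criterion of \cite{MN}.

To describe the barriers, call a family $\cB=(B(\chi))_{\chi\neq\chi_0}$ of multisets of real numbers a \emph{configuration} if $B(\overline\chi)=-B(\chi)$. We define $\ell$ on its positive elements as above. For $u>0$ put
\begin{equation}\label{EB}
E_\cB(u;a)=-C_q(a)-\sum_{\chi\neq\chi_0}\overline\chi(a)\lim_{j\to\infty}\sum_{\substack{\gamma\in B(\chi)\\|\gamma|<2^j}}\frac{e^{i\gamma u}}{\frac12+i\gamma},
\end{equation}
where $1+C_q(a)$ is the number of square roots of $a$ modulo $q$. If $\cB$ consists of the true ordinates and GRH holds, then by the explicit formula $E_\cB(\log x;a)$ differs by $o(1)$ from
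$$E(x;q,a)=\frac{\log x}{\sqrt x}\big(\phi(q)\pi(x;q,a)-\pi(x)\big).$$
We say that $\cB$ \emph{excludes} the ordering $(a_1,\dots,a_r)$ if the limits in \eqref{EB} exist and, for every $u>0$, there are $i<i'$ with $E_\cB(u;a_i)\leq E_\cB(u;a_{i'})-1$.

\begin{thm}\label{T2}
Assume GRH. Let $\eps>0$, and let three distinct reduced classes modulo $q$ be given. There is a configuration $\cB$ of nonzero rational numbers with the following properties.
\begin{enumerate}[\upshape(i)]
\item It arises from the true ordinates by adding finitely many elements and moving each $\gamma$ by $O(\log\log(|\gamma|+3)/\log(|\gamma|+3))$.
\item All but finitely many of its positive elements satisfy $\ell(\gamma)>\gamma/(\log\gamma)^{3+\eps}$.
\item It excludes one of the six orderings of the given classes.
\end{enumerate}
\end{thm}

Besides \eqref{hyp}, the proof of Theorem \ref{T1} uses only the counting function of the zeros, so it applies to such configurations as well. Hence the exponent $3$ is optimal for every modulus with $\phi(q)>2$.

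Our next two results concern large moduli and many contestants. Here only finitely many relations matter. Their critical length is a power of $q$, although there are $\phi(q)!$ orderings.

\begin{thm}\label{T3}
Assume GRH. Let $q$ be large, and suppose that $\ell(\gamma)>q^{15}$ for every $\gamma\in\cZ$ with $\gamma\leq q^7$. Then each of the $\phi(q)!$ orderings holds on a set of positive lower logarithmic density. If also $L(1/2,\chi)\neq0$ for all $\chi\neq\chi_0$, and $r\leq\log q$, then the lower and upper logarithmic densities of \eqref{race} are within $O(q^{-11/10})$ of the probability given by the random model of \cite{RS}.
\end{thm}

The results of \cite{La} are estimates for that probability. They therefore remain valid for the lower and upper densities under the hypotheses of Theorem \ref{T3}. In the other direction, we obtain a barrier in which no zero is added and all zeros are simple.

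\begin{thm}\label{T4}
Assume GRH. Let $0<\eps\leq1/2$, and let $q$ be large in terms of $\eps$. By moving each true ordinate by at most $q^{-\eps/60}$, one can obtain a configuration of nonzero rational numbers such that $\ell(\gamma)>q^{1-\eps}$ for every positive element, and such that all but a proportion $\exp(-q^{1-\eps/2})$ of the $\phi(q)!$ orderings are excluded.
\end{thm}

We do not settle the Shanks--R\'enyi problem under GRH alone, and our configurations are hypothetical, as are those of \cite{FK}. Theorem \ref{T4} shows that a solution would have to distinguish the true zeros from a perturbation of them which is far smaller than the spacing of the low zeros of an individual $L$-function.

The exponent $3$ arises as follows. The ordinates in $[T,2T]$ contribute $N\asymp T\log T$ terms of size $1/T$ to the explicit formula. If they satisfy no relation of length at most $k$, their sum can be pushed a distance of about $\sqrt{kN}/T$ in any direction. For suitable rational ordinates it cannot be pushed much further. These two facts are analogous to Tiet\"av\"ainen's bound \cite{Ti} for the covering radius of a code in terms of its dual distance, and to the Gilbert--Varshamov construction. With $k=T/(\log T)^A$, the sum of these distances over dyadic $T$ diverges precisely when $A\leq3$.

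Section 2 describes the limiting distribution without any independence hypothesis. Theorems \ref{T1} and \ref{T3} are proved in Section 3. In Section 4 we construct a random configuration of rational ordinates, and in Section 5 we use it to prove Theorems \ref{T2} and \ref{T4}.

\section{The measure $\mu_q$}

We assume GRH from now on. We write $\phi=\phi(q)$ and $\rho=\frac12+i\gamma$. Unless stated otherwise, $\chi$ runs over the nonprincipal characters modulo $q$. We let $\chi^*$ be the primitive character inducing $\chi$, and $q^*$ its conductor. For $T\geq2$ one has
\begin{equation}\label{count}
\#\{\gamma\in\cZ(\chi):\gamma\leq T\}=\frac T{2\pi}\log\frac{q^*T}{2\pi e}+O(\log qT),
\end{equation}
and $L(s,\chi)$ has $O(\log q(|t|+2))$ zeros with $|\gamma-t|\leq1$ (see \cite[Chapters 10 and 14]{MV}).

Vectors in $\R^\phi$ are indexed by the reduced classes. We denote the Euclidean norm by $\|\cdot\|$, the $\ell^1$ norm by $\|\cdot\|_1$, and the hyperplane $\sum_ay_a=0$ by $H$. For complex numbers $w=(w_\chi)$ define $V(w)\in H$ by
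$$V(w)_a=\re\sum_\chi\overline\chi(a)w_\chi.$$
Orthogonality of characters gives
\begin{equation}\label{pars}
\|V(w)\|^2\leq\phi\sum_\chi|w_\chi|^2,\qquad\|V(w)\|_1\leq\phi\Big(\sum_\chi|w_\chi|^2\Big)^{1/2}\leq\phi^{3/2}\max_\chi|w_\chi|.
\end{equation}
Every $y\in H$ equals $V(w)$ for some $w$ with $\max|w_\chi|\leq\max|y_a|$. The vector $C_q$ is the image under $V$ of the indicator function of the real characters.

Let $G$ be the compact dual of the discrete group generated by $\cZ$, and let $\ex$ denote integration against its Haar probability measure. For $g\in G$ put $\xi_\gamma=g(\gamma)$. The monomial $\prod\xi_\gamma^{n_\gamma}$, whose \emph{degree} is $\sum|n_\gamma|$, has mean $1$ if $\sum n_\gamma\gamma=0$ and mean $0$ otherwise. By a polynomial we mean a finite linear combination of such monomials. With $m_\chi$ the order of $L(s,\chi)$ at $1/2$, define
$$W_\chi=\sum_{\gamma\in\cZ(\chi)}\frac{\xi_\gamma}{\rho},\qquad F=-C_q-2V(m)-2V(W).$$
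By the Hausdorff--Young inequality and the bound for zeros in unit intervals, these series converge in $L^4(G)$. The same bound gives
\begin{equation}\label{tail}
\ex\Big|\sum_{\gamma\in\cZ(\chi),\ \gamma>T}\frac{\xi_\gamma}\rho\Big|^2\ll\frac{\log^2qT}{T}.
\end{equation}

Rubinstein and Sarnak \cite[Theorem 1.1 and Section 2.1]{RS} proved under GRH alone that $(E(x;q,a))_a$ has a limiting logarithmic distribution $\mu_q$. It is the limit of the distributions of the truncated explicit formulas, so by the Kronecker--Weyl theorem it is the law of $F$. The lower density of \eqref{race} is thus at least the $\mu_q$-measure of the open cone $y_{a_1}>\dots>y_{a_r}$. The upper density is at most the measure of the closure of this cone.

For a finite set $\cS\subset\cZ$, let $\ex^\cS$ denote the expectation obtained on replacing the $\xi_\gamma$, $\gamma\in\cS$, by uniform variables on the unit circle which are independent of each other and of $g$.

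\begin{lem}\label{dec}
Let $f$ be a polynomial. Suppose that each monomial of $f$ which involves a variable from $\cS$ has degree less than $\ell(\gamma)$ for at least one of the $\gamma$ that it involves. Then $\ex f=\ex^\cS f$.
\end{lem}
\begin{proof}
Such a monomial does not correspond to a relation, so both of its expectations vanish. The other monomials have the same expectation on both sides.
\end{proof}

We shall apply this to polynomials multiplied by $\|F-y\|^2$. This factor counts as a polynomial of degree $2$, as one sees by truncating $F$ and passing to the limit in $L^2$.

A Riesz product shifts the means of the $\xi_\gamma$, but its degree is too large for Lemma \ref{dec}. The next lemma achieves the same effect with a much smaller degree.

\begin{lem}\label{riesz}
Let $\xi_1,\dots,\xi_n$ be independent and uniform on the unit circle. Let $D$ be an integer with $2^D\geq4n$, and let $\beta_i$ be complex numbers with $|\beta_i|\leq1/2$ and $\sum|\beta_i|^2\leq D/24$. There is a polynomial $P\geq0$ of degree at most $2D$ and mean $1$ such that, for all complex $c_i$,
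$$\ex\,P\Big|\sum_ic_i(\xi_i-\beta_i)\Big|^2\leq8\sum_i|c_i|^2.$$
\end{lem}
\begin{proof}
Choose $b_i$ with $|b_i|\leq1$ and $\overline{b_i}/(1+|b_i|^2)=\beta_i$, and put
$$h=\prod_i\frac{1+b_i\xi_i}{\sqrt{1+|b_i|^2}}.$$
With respect to the probability density $|h|^2$, the $\xi_i$ are independent with means $\beta_i$. Hence $Y=\sum c_i(\xi_i-\beta_i)$ satisfies $\|hY\|_{L^2}\leq\|c\|$.

Let $h_D$ be the part of $h$ of degree at most $D$. Then $\|h-h_D\|_{L^2}^2$ is the probability of more than $D$ successes in independent trials with success probabilities $p_i=|b_i|^2/(1+|b_i|^2)\leq4|\beta_i|^2$. This probability is at most
$$4^{-D}\prod_i(1+3p_i)\leq4^{-D}e^{D/2}\leq2^{-D}.$$
Since $|Y|\leq2\sqrt n\|c\|$, we get $\|h_DY\|_{L^2}\leq2\|c\|$. Also $\|h_D\|_{L^2}^2\geq1/2$. We may therefore take $P=|h_D|^2/\|h_D\|_{L^2}^2$.
\end{proof}

\section{The support of $\mu_q$: Proof of Theorems \ref{T1} and \ref{T3}}

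\begin{pro}\label{support}
Let $k(t)$ be a positive function such that $k(t)/\sqrt t$ is nondecreasing for large $t$. Let $n_j(\chi)$ be the number of $\gamma\in\cZ(\chi)$ with $2^j\leq\gamma<2^{j+1}$ and $\ell(\gamma)>k(2^j)$. If
\begin{equation}\label{div}
\sum_j2^{-j}\min\Big(n_j(\chi),\sqrt{n_j(\chi)k(2^j)}\Big)=\infty
\end{equation}
for every $\chi\neq\chi_0$, then the support of $\mu_q$ is the whole of $H$.
\end{pro}

With $k(t)=t^2$, condition \eqref{div} holds whenever the reciprocals of the self-sufficient ordinates of $\chi$ have a divergent sum. This is the condition used in \cite{MN}.

\begin{proof}
Implied constants in this proof may depend on $q$ and $k$. Fix $y\in H$, $\delta>0$, and a point $y_0$ in the support of $\mu_q$. The set $U=\{\|F-y_0\|<\delta/2\}$ has positive measure. Approximate $1_U$ in $L^4$ by a polynomial $f$, and put $Q=|f|^2/\ex|f|^2$. Since $F\in L^4$, we may arrange that
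$$Q\geq0,\qquad\ex Q=1,\qquad\ex\,Q\|F-y_0\|^2\leq\delta^2.$$
Write $y-y_0=-2V(w)$. We shall use large ordinates to move from $y_0$ to $y$.

Let $\cS_j$ be the set of ordinates counted by the $n_j(\chi)$, and put
$$D_j=\lfloor k(2^j)/10\rfloor,\qquad\alpha_j(\chi)=\min\bigg(\frac12,\Big(\frac{D_j}{24\phi\,n_j(\chi)}\Big)^{1/2}\bigg).$$
We have $D_j\gg2^{j/2}$ and $|\cS_j|\ll j2^j$. Choose $j_0$ so large that the variables of $Q$ have ordinates below $2^{j_0}$, and that for all $j\geq j_0$ we have $2^{D_j}\geq4|\cS_j|$ and
\begin{equation}\label{deg}
\deg Q+2+\sum_{j_0\leq i\leq j}2D_i\leq k(2^j).
\end{equation}
This is possible because $\sum_{j_0\leq i\leq j}k(2^i)\leq k(2^j)/(1-2^{-1/2})<3.5\,k(2^j)$.

By \eqref{div}, the series $\sum_j\alpha_j(\chi)n_j(\chi)2^{-j}$ diverges for each $\chi$. We can therefore find $j_1$ and complex numbers $t_\chi$ with $|t_\chi|\leq1$ such that the following holds. If $\cS=\bigcup_{j_0\leq j\leq j_1}\cS_j$, and $\beta_\gamma=t_\chi\alpha_j(\chi)\rho/|\rho|$ for $\gamma\in\cS_j\cap\cZ(\chi)$, then
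$$\sum_{\gamma\in\cS\cap\cZ(\chi)}\frac{\beta_\gamma}\rho=w_\chi\qquad\text{for every }\chi.$$
Since $\sum_{\gamma\in\cS_j}|\beta_\gamma|^2\leq D_j/24$, Lemma \ref{riesz} provides a polynomial $P_j$ in the variables of $\cS_j$. Let $P=\prod_{j_0\leq j\leq j_1}P_j$. Split $F=F'-2V(W^\cS)$, where $W^\cS$ consists of the terms of $W$ indexed by $\cS$. By Minkowski's inequality and \eqref{pars},
$$\Big(\ex^\cS P\,\|2V(W^\cS)-2V(w)\|^2\Big)^{1/2}\ll\sum_{j\geq j_0}\Big(\sum_{\gamma\in\cS_j}|\rho|^{-2}\Big)^{1/2}\ll\sum_{j\geq j_0}(j2^{-j})^{1/2}.$$
If $j_0$ was chosen large enough, the left side is at most $\delta$.

Consider a monomial of $QP\|F-y\|^2$ which involves a variable from $\cS$. Let $j$ be the largest index for which it involves some $\gamma\in\cS_j$. By \eqref{deg}, its degree is at most $k(2^j)<\ell(\gamma)$. Thus Lemma \ref{dec} applies to $QP\|F-y\|^2$, and likewise to $QP$ and to $Q\|F-y_0\|^2$. The last two applications give $\ex QP=1$ and
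$$\ex\,Q\|F'-y_0\|^2\leq\ex\,Q\|F-y_0\|^2\leq\delta^2,$$
since under $\ex^\cS$ the vector $W^\cS$ has mean zero and is independent of $(Q,F')$. The first application gives
$$\ex\,QP\|F-y\|^2\leq2\,\ex\,Q\|F'-y_0\|^2+2\,\ex^\cS P\,\|2V(W^\cS)-2V(w)\|^2\leq4\delta^2.$$
As $QP$ is a probability density, $\|F-y\|<3\delta$ on a set of positive measure.
\end{proof}

For the existence of the densities much less is needed. We follow Zygmund's argument for lacunary series \cite[Chapter V]{Zy}.

\begin{pro}\label{atoms}
If $\ell(\gamma)\geq5$ for all but finitely many $\gamma\in\cZ$, then $F_a\neq F_b$ almost everywhere, for any distinct classes $a$ and $b$.
\end{pro}
\begin{proof}
Let $\Lambda=\{\pm\gamma:\ell(\gamma)\geq5\}$. The spectrum of $f=F_a-F_b$ lies in $\Lambda\cup\Lambda_0$, where $\Lambda_0$ is finite. It is infinite, because some $\chi$ has $\chi(a)\neq\chi(b)$ and the large ordinates of this character are not repeated in $\cZ$.

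Suppose that $f$ vanishes on a set of positive measure. Let $f_t$ be the translate of $f$ by the element $\gamma\mapsto e^{i\gamma t}$ of $G$. For every $\eta>0$, the functions $f_t$ with $|t|<\eta$ span a space of infinite dimension. Translation is continuous in $L^1(G)$. So we can choose inductively a sequence $t_n$, tending to $0$ quickly, such that the $f_{t_n}$ are linearly independent and all vanish on a common set $B$ of measure $\beta>0$.

A nonzero number has at most two representations as $\lambda-\lambda'$ with $\lambda,\lambda'\in\Lambda$. By Parseval's identity, $\sum_{\lambda\neq\lambda'}|\widehat{1_B}(\lambda-\lambda')|^2$ converges. After removing a finite set $\Lambda_1$ from $\Lambda$, this sum is at most $\beta^2/4$. The Cauchy--Schwarz inequality then gives $\ex\,1_B|h|^2\geq\frac12\beta\,\ex|h|^2$ for every $h\in L^2$ with spectrum in $\Lambda\setminus\Lambda_1$. Some nontrivial linear combination of the $f_{t_n}$ has its spectrum in this set and vanishes on $B$. This is a contradiction.
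\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume that $\eps\leq1$. Take $k(t)=t/(\log t)^{3-\eps}$. By \eqref{count} and \eqref{hyp} we have $n_j(\chi)\asymp j2^j$ for large $j$. The terms of \eqref{div} are therefore $\gg j^{-1+\eps/2}$, and the series diverges. Proposition \ref{support} shows that each open cone has positive measure, and Proposition \ref{atoms} shows that its boundary has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $K=\lfloor q^{13/2}\rfloor$ and $\cS=\{\gamma\in\cZ:\gamma\leq K\}$. By \eqref{count}, $K|\cS|+2\leq q^{15}$. Let $\mathcal F(\xi)=\sum_{|n|<K}(1-|n|/K)\xi^n$ be the Fej\'er kernel. With respect to this density, $\xi$ has mean $1-1/K$, and the mean of $|\xi-1|^2$ is $2/K$.

Given an ordering $(a_1,\dots,a_\phi)$, define $y\in H$ by $y_{a_i}=(\phi+1-2i)/(2\phi)$. Since $m_\chi\ll\log q$, we can write $y=-C_q-2V(m)-2V(w)$ with $w_\chi\ll\log q$. For each $\chi$, the numbers $1/|\rho|$ with $\gamma\in\cS\cap\cZ(\chi)$ are at most $2$, and their sum is $\gg\log^2q$. Hence there are numbers $\eta_\gamma$ of modulus $1$ with
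$$\Big(1-\frac1K\Big)\sum_{\gamma\in\cS\cap\cZ(\chi)}\frac{\eta_\gamma}\rho=w_\chi.$$
Put $P=\prod_{\gamma\in\cS}\mathcal F(\xi_\gamma\overline{\eta_\gamma})$. Lemma \ref{dec}, \eqref{pars} and \eqref{tail} give $\ex P=1$ and
$$\ex\,P\|F-y\|^2\ll\frac{\phi^2\log^2q}{K}.$$
Thus $\|F-y\|<1/(2\phi)$ on a set of positive measure. On this set the coordinates of $F$ are in the given order.

Now suppose that every $m_\chi$ is zero. Let $X$ be the vector obtained from $F$ by making all the $\xi_\gamma$ independent; this is the model of \cite{RS}. We compare $F$ and $X$ on Lipschitz functions (see \cite{BHU} for a systematic use of such comparisons). Let $\Phi$ be a $1$-Lipschitz function on $\R^\phi$. By \eqref{pars} and \eqref{tail}, deleting the terms outside $\cS$ changes $\ex\Phi(F)$ and $\ex\Phi(X)$ by $O(\phi K^{-1/2}\log q)$. What remains is a function of the variables in $\cS$. Convolving it with $\mathcal F$ in each variable changes it uniformly by $O(\phi K^{-1/2}\log^2q)$, by \eqref{pars} and Minkowski's inequality. The result is a polynomial to which Lemma \ref{dec} applies. Therefore
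\begin{equation}\label{wass}
\ex\Phi(F)-\ex\Phi(X)\ll q^{-9/4}\log^2q.
\end{equation}

For $a\neq b$, some $\chi$ has $|\chi(a)-\chi(b)|\geq1$, and this character has three ordinates of size $O(\log q)$. Since $|J_0|^3$ is integrable, Fourier inversion shows that $X_a-X_b$ has a density bounded by $O(\log q)$. The indicator function of the cone lies between two functions with Lipschitz constant $O(q^{9/8})$ which differ only where some $|y_{a_i}-y_{a_{i+1}}|$ is at most $q^{-9/8}$. Applying \eqref{wass} to them gives a total error $O(q^{-9/8}\log^2q)$.
\end{proof}

\section{A random configuration of rational ordinates}

Fix $0<\eps\leq1/2$, on which implied constants may now depend. Let
$$L=\max\big(\lceil q^{\eps/50}\rceil,L_0\big),\qquad L_j=L+j,$$
where the integer $L_0=L_0(\eps)$ is large. In particular $L\geq\log^2q$ for every $q\geq3$. An ordinate has \emph{level} $0$ if $|\gamma|<2$, and level $j\geq1$ if $2^j\leq|\gamma|<2^{j+1}$. Each character has $O(2^jL_j)$ ordinates of level $j$.

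With $A$ a large absolute integer, put
$$k_j=\lceil q^{1-\eps}\rceil+\bigg\lfloor\frac{2^{j-L}}{(j+1)^{3+\eps/2}}\bigg\rfloor,\qquad\nu_j=Ak_j\lceil L+\log(j+1)\rceil,\qquad M_j=2^{\nu_j}.$$
These sequences are nondecreasing, so $M_j\mid M_{j+1}$. Also $\nu_j\geq3L_j$.

Pair each ordinate $\gamma$ of $\chi$ with the ordinate $-\gamma$ of $\overline\chi$. This can be done at $\gamma=0$ as well, because $m_\chi$ is even for real $\chi$. Choose a representative $\gamma\geq0$ from each pair. If it has level $j$, let $\gamma^0$ be a nearest point of $M_j^{-1}\Z$, and set
$$\gamma'=\gamma^0+\frac{\eta_1+\dots+\eta_{s_j}}{M_j},\qquad s_j=\lceil10\log L_j\rceil.$$
Here the $\eta_i$ are uniform on the integers of absolute value at most $\lceil20M_j/L_j\rceil$, and all choices are independent. Move the other member of the pair to $-\gamma'$. This defines a random configuration $\cB$ of rational numbers, with
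\begin{equation}\label{move}
|\gamma'-\gamma|\ll\frac{\log L_j}{L_j}.
\end{equation}

\begin{lem}\label{girth}
With probability at least $9/10$, the following holds for every $j$. No relation of length at most $k_j$ among the numbers $1,2,4$ and the moved representatives involves a representative of level $j$.
\end{lem}
\begin{proof}
Since $k_j$ is nondecreasing, it suffices to consider relations whose highest level is $j$. There are $N\ll q2^jL_j$ numbers available for such a relation, and $\log(2+N/k_j)\ll L+\log(j+1)$. If $A$ is large, the number of possible coefficient vectors is therefore at most
$$2^{k_j}\binom{N+k_j}{k_j}\leq\Big(\frac{2e(N+k_j)}{k_j}\Big)^{k_j}\leq M_j^{1/2}.$$
A given relation determines one $\gamma'$ of level $j$ in terms of the others, so it holds with probability at most $L_j/M_j$. Finally, $\sum_jL_jM_j^{-1/2}<1/10$.
\end{proof}

On this event the elements of $\cB$ are nonzero and distinct. They satisfy $\ell(\gamma)>q^{1-\eps}$, and $\ell(\gamma)>\gamma/(\log\gamma)^{3+\eps}$ when $\gamma$ is large. The last inequality survives if we add finitely many copies of $\pm1,\pm2,\pm4$. The same proof works with $k_j=2^{j+2}$, and then yields rational configurations satisfying \eqref{hyp}.

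We now study the sums
$$Z_{j,\chi}(u)=\sum_{\gamma\text{ of level }j}\frac{e^{i\gamma'u}}{\frac12+i\gamma'},$$
where $\gamma$ runs over the ordinates of $\chi$ of either sign. The function $Z_{j,\chi}$ has period $2\pi M_j$, and
\begin{equation}\label{triv}
Z_{j,\chi}(u)\ll L_j,\qquad Z_{j,\chi}'(u)\ll2^jL_j.
\end{equation}
For the rest of the paper, $\ex$ refers to the random choice of $\cB$.

\begin{lem}\label{fluct}
With probability at least $9/10$,
$$\sum_{j>L}\max_\chi\sup_{u\in\R}|Z_{j,\chi}(u)-\ex Z_{j,\chi}(u)|\ll L^{-8}.$$
\end{lem}
\begin{proof}
For fixed $u$, the sum $Z_{j,\chi}(u)$ consists of $O(2^jL_j)$ independent terms of size $O(2^{-j})$. Let $t_j=C(L_j\nu_j2^{-j})^{1/2}$, with $C$ a large constant. By Hoeffding's inequality, a deviation exceeding $t_j$ has probability at most $M_j^{-5}$. Take a union bound over $j$, over $\chi$, and over a grid of spacing $1/M_j$ in one period. By \eqref{triv}, the deviation is then $O(t_j)$ for every $u$. For $j>L$ we have
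$$t_j^2\ll jL(\log j)\big(q2^{-j}+2^{-L}j^{-3-\eps/2}\big).$$
Since $q\leq2^{L/2}$, it follows that $\sum_{j>L}t_j\ll2^{-L/5}$.
\end{proof}

The expectations retain the contribution of the primes. To evaluate them we need an explicit formula for a dyadic range of zeros. Put $\theta(y)=\min(|y|,1/|y|)$, and note that
\begin{equation}\label{theta}
\sum_{j\geq0}\theta(2^jy)\ll1\qquad\text{uniformly for }y\in\R.
\end{equation}

\begin{lem}\label{explicit}
Let $T\geq2$. There are real functions $\kappa,\tilde\kappa,\Omega$, depending only on $T$, such that
\begin{multline*}
\sum_{T\leq|\gamma|<2T}\frac{e^{i\gamma v}}\rho=\Omega(v)+\kappa(v)\log q^*+O\Big(\frac{\log qT}T\Big)\\
-\sum_{n\geq2}\frac{\Lambda(n)}{\sqrt n}\Big(\chi^*(n)\tilde\kappa(v-\log n)+\overline{\chi^*}(n)\tilde\kappa(v+\log n)\Big)
\end{multline*}
for every $\chi\neq\chi_0$ and every real $v$, the sum being over the true ordinates of $\chi$. Moreover $\kappa(y),\tilde\kappa(y)\ll\theta(Ty)$ and $\Omega(y)\ll\theta(Ty)\log T$, and $\tilde\kappa$ is supported in $[-1,1]$.
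\end{lem}
\begin{proof}
Write $\hat h(y)=\int h(t)e^{-ity}\,dt$. If $\hat h$ is smooth and compactly supported, the Guinand--Weil formula \cite[Theorem 12.13]{MV} reads
$$\sum_\gamma h(\gamma)=\frac1{2\pi}\int h(t)\Psi(t)\,dt-\frac1{2\pi}\sum_n\frac{\Lambda(n)}{\sqrt n}\Big(\chi^*(n)\hat h(\log n)+\overline{\chi^*}(n)\hat h(-\log n)\Big).$$
Here $\Psi(t)=\log(q^*/\pi)+\re\frac{\Gamma'}{\Gamma}\big(\frac14+\frac{\mathfrak a}2+\frac{it}2\big)$, where $\chi(-1)=(-1)^{\mathfrak a}$ and $\mathfrak a\in\{0,1\}$.

Let $f(t)=1/(it)$ for $T\leq|t|<2T$, and $f(t)=0$ otherwise. Fix a real even function $\psi$ with $\hat\psi$ smooth, supported in $[-1,1]$, and equal to $1$ at $0$. Take $h(t)=e^{itv}(f*\psi)(t)$. If $d(t)$ is the distance from $t$ to $\{\pm T,\pm2T\}$, then
$$(f*\psi)(t)-f(t)\ll T^{-2}1_{|t|\leq2T}+T^{-1}(1+d(t))^{-2}.$$
So we may replace $f*\psi$ by $f$, both in the sum over zeros and in the integral, at a cost $O(T^{-1}\log qT)$. At the same cost we may replace $1/(i\gamma)$ by $1/\rho$, and $\Psi(t)$ by $\log(q^*|t|/2\pi)$. This gives the stated formula with
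$$\kappa(y)=\frac1\pi\int_T^{2T}\frac{\sin ty}t\,dt,\qquad\tilde\kappa=\kappa\hat\psi,\qquad\Omega(y)=\frac1\pi\int_T^{2T}\frac{\sin ty}t\log\frac t{2\pi}\,dt.$$
The bounds follow from $|\sin ty|\leq|ty|$ and from integration by parts.
\end{proof}

We can now show that the high ordinates make a bounded contribution, apart from a singularity at the class $1$. Let $\mathbf e$ be the coordinate vector of that class, and $\mathbf 1$ the vector with all coordinates equal to $1$.

\begin{pro}\label{high}
On the event of Lemma \ref{fluct}, the series $R(u)=\sum_{j>L}V(Z_j(u))$ converges for every $u>0$. Moreover $R(u)=R^*(u)+\Omega^*(u)(\phi\mathbf e-\mathbf1)$, where
$$\|R^*(u)\|_1\ll\phi\log q+\phi^{3/2}L^{-8},\qquad\Omega^*(u)\ll\frac1{\operatorname{dist}(u,2\pi\Z)}.$$
\end{pro}
\begin{proof}
By Lemma \ref{fluct} and \eqref{pars}, we may replace $Z_{j,\chi}$ by its expectation. For $j>L$ let $v_j\equiv u\pmod{2\pi M_j}$ with $|v_j|\leq\pi M_j$. Using \eqref{move} and $L_j\leq2j$, we get
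$$\ex Z_{j,\chi}(u)=\omega_j(v_j)\sum_{\gamma\text{ of level }j}\frac{e^{i\gamma^0v_j}}\rho+O(j2^{-j}).$$
Here $\omega_j$ is the characteristic function of $\gamma'-\gamma^0$, which is the $s_j$-th power of a normalized Dirichlet kernel. It is real, and
$$|\omega_j(v_j)|\leq\min\Big(1,\frac{\pi L_j}{40|v_j|}\Big)^{s_j}.$$
If $|v_j|>j/2$, this is at most $(\pi/10)^{s_j}\leq j^{-10}$, so the expectation is $O(j^{-9})$. By \eqref{pars}, such indices contribute $O(\phi^{3/2}L^{-8})$ to $\|R^*\|_1$.

Let $J$ be the set of $j>L$ with $|v_j|\leq j/2$. For $j\in J$ we replace $\gamma^0$ by $\gamma$, at a cost $O(j^2/M_j)$, and apply Lemma \ref{explicit} with $T=2^j$. The error terms again contribute $O(\phi^{3/2}L^{-8})$. The terms $\Omega$ do not depend on $\chi$, so they contribute $\Omega^*(u)(\phi\mathbf e-\mathbf1)$ with
$$\Omega^*(u)\ll\sum_{j\in J}j\,\theta(2^jv_j).$$
This sum converges for every $u>0$, since $v_j=u$ for large $j$. It satisfies the stated bound because $|v_j|\geq\operatorname{dist}(u,2\pi\Z)$.

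For any subgroup $\mathcal X$ of the character group and any reduced class $b$, the vector $a\mapsto\sum_{\chi\in\mathcal X}\overline\chi(a)\chi(b)$ has $\ell^1$ norm $\phi$. If $n$ is a power of $p$, then $\chi^*(n)=1_{\mathcal X}(\chi)\chi(b)$ for a suitable $b$, where $\mathcal X$ is the group of characters with conductor prime to $p$. Also
$$\log q^*=\sum_{p^i\mid q,\ i\geq1}\big(1-1_{p^i\nmid q^*}\big)\log p,$$
and each condition $p^i\nmid q^*$ defines a subgroup. Thus $V$ maps $(\chi^*(n))_\chi$ and its conjugate to vectors of $\ell^1$ norm $O(\phi)$, and it maps $(\log q^*)_\chi$ to a vector of $\ell^1$ norm $O(\phi\log q)$. It remains to prove that
\begin{equation}\label{two}
\sum_{j\in J}\theta(2^jv_j)\ll1\qquad\text{and}\qquad\sum_{j\in J}\Pi_j(\pm v_j)\ll1,
\end{equation}
where
$$\Pi_j(v)=\sum_{|v-\log n|\leq1}\frac{\Lambda(n)}{\sqrt n}\,\theta\big(2^j(v-\log n)\big).$$

All the $v_j$ lie in $u+2\pi\Z$, and this set has at most one element in $(-1,1)$. So the first bound follows from \eqref{theta}. For the second, suppose that $|v|\leq j/2$ and that the sum $\Pi_j(v)$ is not empty. Let $n_v$ be an integer nearest to $e^v$. The other terms have $|v-\log n|\gg|n-n_v|e^{-|v|}$, and hence
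$$\Pi_j(v)\ll(1+|v|)e^{-|v|/2}\,\theta\big(2^j(v-\log n_v)\big)+(1+|v|)^2e^{|v|/2}2^{-j}.$$
The last term is $O(2^{-j/2})$. We sum the first term over $j$ for each fixed $v$ using \eqref{theta}, and then over $v\in\pm u+2\pi\Z$. This proves \eqref{two}.
\end{proof}

The same estimates show that $\sum_jZ_{j,\chi}(u)$ converges for each $\chi$. Truncating by level instead of by $|\gamma'|<2^j$ changes a partial sum by $O(L_j2^{-j})$. Hence the limits in \eqref{EB} exist, and
\begin{equation}\label{split}
\big(E_\cB(u;a)\big)_a=Y(u)-R(u),\qquad\text{where }Y(u)=-C_q-\sum_{j\leq L}V(Z_j(u)).
\end{equation}

\section{Barriers on the critical line: Proof of Theorems \ref{T2} and \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $\eps\leq1/2$. Fix a configuration $\cB$ for which the events of Lemmas \ref{girth} and \ref{fluct} both hold. In this proof implied constants may depend on $q$. By \eqref{split} and Proposition \ref{high}, the difference $E_\cB(u;a)-E_\cB(u;b)$ is bounded for $u>0$ if $a,b\neq1$. For arbitrary classes, it is bounded outside any fixed neighbourhood of $2\pi\Z$. In the spirit of \cite{FK}, we now add zeros of large multiplicity at the heights $1$, $2$ and $4$. Properties (i) and (ii) will then follow from \eqref{move} and Lemma \ref{girth}.

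Name the three classes $a,b,c$ so that $a,b\neq1$ and $c^{-1}\notin\{a,b\}$. This is possible: take $c=1$ if this class occurs, and otherwise use the fact that at most two of the three classes are inverse to each other.

Given a class $d$, a complex number $\tau$ and a height $n$, add $\lfloor2|\tau|+2\re(\tau\chi(d))\rfloor$ copies of $n$ to $B(\chi)$, and as many copies of $-n$ to $B(\overline\chi)$, for each $\chi$. Up to $O(1)$ and a term independent of the class $x$, this changes $E_\cB(u;x)$ by
\begin{equation}\label{add}
-2\phi\,\re\bigg(\frac{e^{inu}}{\frac12+in}\Big(\tau1_{x=d}+\overline\tau1_{x=d^{-1}}+2|\tau|1_{x=1}\Big)\bigg).
\end{equation}

The function $h(u)=\re\big(e^{iu}/(\frac12+i)\big)$ vanishes exactly on $u_0+\pi\Z$, where $e^{iu_0}=(2-i)/\sqrt5$. Let $\omega=i$ if $b=a^{-1}$, and $\omega=1$ otherwise. There are real numbers $t_2,t_4$ such that the $\pi$-periodic function
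$$f(u)=\re\bigg(\omega t_2\frac{e^{2iu}}{\frac12+2i}+\omega t_4\frac{e^{4iu}}{\frac12+4i}\bigg)$$
equals $1$ at both $0$ and $u_0$. Indeed, up to positive factors in each column, the values of the two fractions at these points form the matrix
$$\begin{pmatrix}1-4i&1-8i\\(-13-16i)/5&(-199+32i)/25\end{pmatrix},$$
whose real and imaginary parts are both nonsingular. Choose a $\pi$-periodic neighbourhood $U$ of $\{0,u_0\}+\pi\Z$ on which $f\geq1/2$.

Let $K$ be large. Apply \eqref{add} with $(d,\tau,n)$ equal to $(c,K^2,1)$, $(a,K\omega t_2,2)$ and $(a,K\omega t_4,4)$, and call the new configuration $\cB'$. There are constants $\lambda,\lambda'>0$ such that
\begin{align*}
E_{\cB'}(u;a)-E_{\cB'}(u;b)&=-\lambda Kf(u)+O(1)&&\text{for all }u>0,\\
E_{\cB'}(u;c)-E_{\cB'}(u;x)&=-\lambda'K^2h(u)+O(K)&&\text{for }u\notin U\text{ and }x\in\{a,b\}.
\end{align*}
Off $U$, the function $|h|$ is bounded away from zero. So for large $K$, the class $b$ is ahead of $a$ by at least $1$ on $U$, while off $U$ the class $c$ is either ahead of both or behind both by at least $1$. The ordering $(a,c,b)$ is therefore excluded.
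\end{proof}

For Theorem \ref{T4} we use the seminorm
$$N(y)=\min_{t\in\R}\sum_{a\neq1}|y_a-t|.$$
It is at most $\|y\|_1$, and it vanishes on $\mathbf e$ and $\mathbf1$. We assume that $q$ is large, so that $L=\lceil q^{\eps/50}\rceil$, and we put $\Delta=\phi^{3/2}L^{-7}$. We first show that the contestants are unlikely to be close together at any given time.

\begin{lem}\label{spread}
There is a constant $c_0>0$ such that, for each real $u$, the probability that $N(Y(u))<10\Delta$ is $O(\exp(-c_0\phi L^{-17}))$.
\end{lem}
\begin{proof}
Let $Y^\circ=Y(u)-\ex Y(u)$, and let $\sigma_a^2$ be the variance of $Y^\circ_a$. A representative $\gamma$ of level at most $L$, belonging to $\chi$, contributes $-2\re(\overline\chi(a)X_\gamma)$ to $Y_a(u)$, where $X_\gamma=e^{i\gamma'u}/(\frac12+i\gamma')$. These contributions are independent and bounded, and $\sigma_a^2\ll\phi L$.

If $\chi$ is not real, then $\gamma$ contributes
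$$2\phi\,\ex|X_\gamma-\ex X_\gamma|^2\geq2\phi\operatorname{Var}|X_\gamma|$$
to $\sum_a\sigma_a^2$. Consider the level $j$ with $L\leq2^j<2L$. By \eqref{count}, it contains $\gg\phi$ representatives whose character is not real. For these, $\gamma'$ has variance $\gg L^{-2}$. The derivative of $|X_\gamma|=(\frac14+\gamma'^2)^{-1/2}$ with respect to $\gamma'$ has constant sign and size $\gg L^{-2}$. Hence $\operatorname{Var}|X_\gamma|\gg L^{-6}$, and $\sum_a\sigma_a^2\gg\phi^2L^{-6}$.

The fourth moment of $Y^\circ_a$ is $O(\sigma_a^4+\sigma_a^2)$. By H\"older's inequality, $\ex|Y_a^\circ|\gg\sigma_a^2/(1+\sigma_a)$. It follows that
$$\ex\|Y^\circ\|_1\gg\phi^{3/2}L^{-13/2}.$$
Now let $y\in H$, and let $t$ attain the minimum in $N(y)$. Then $(\phi-1)|t|\leq N(y)+|y_1|$, so that $\|y\|_1\leq2N(y)+2|y_1|$. Since $\ex|Y_1^\circ|\ll\sqrt{\phi L}$, we obtain $\ex N(Y^\circ)\gg\phi^{3/2}L^{-13/2}$. If $\widetilde Y$ is an independent copy of $Y(u)$, then Jensen's inequality gives
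$$2\,\ex N(Y(u))\geq\ex N(Y(u)-\widetilde Y)\geq\ex N(Y^\circ)\gg\phi^{3/2}L^{-13/2}.$$

Finally, $N(Y(u))$ is a convex function of the independent variables $\sum_{j\leq L}Z_{j,\chi}(u)$, taking one for each pair $\{\chi,\overline\chi\}$. These variables are $O(L^2)$ by \eqref{triv}, and the function has Lipschitz constant $O(\phi)$ by \eqref{pars}. By Talagrand's inequality for convex Lipschitz functions of bounded independent variables \cite[Section 4.1]{Ta}, a deviation of size $t$ from the mean has probability $O(\exp(-ct^2/(\phi^2L^4)))$ for some $c>0$. Take $t$ to be half the mean, and note that $t\geq10\Delta$ for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The function $Y$ has period $2\pi M_L$. Let $\mathcal U$ be a grid of spacing $4^{-L}$ in one period. Since $k_L=\lceil q^{1-\eps}\rceil$, we have
\begin{equation}\label{grid}
\log|\mathcal U|\ll q^{1-\eps}L=o(\phi L^{-18}).
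\end{equation}
By Lemmas \ref{girth}, \ref{fluct} and \ref{spread}, we can fix a configuration $\cB$ for which the events of the first two lemmas hold and $N(Y(u^*))\geq10\Delta$ for all $u^*\in\mathcal U$. The assertions about the displacement and about $\ell$ follow from \eqref{move} and Lemma \ref{girth}.

Write $E(u)$ for the vector in \eqref{split}. By \eqref{pars}, \eqref{triv} and Proposition \ref{high}, for every $u>0$ there is $u^*\in\mathcal U$ such that
\begin{equation}\label{near}
N\big(E(u)-Y(u^*)\big)\leq\Delta.
\end{equation}
In particular $N(E(u))\geq9\Delta$.

Choose an ordering of the $\phi$ classes uniformly at random. Delete the class $1$, and let $b_1,\dots,b_{2s+1}$ be the remaining classes in order. Put
$$\Lambda(y)=\sum_{i=1}^s\big(y_{b_i}-y_{b_{2s+2-i}}\big),$$
so that $|\Lambda(y)|\leq N(y)$ for every $y$. Suppose that the ordering is not excluded. Then for some $u>0$, the vector $y=E(u)$ satisfies $y_{b_i}>y_{b_{i'}}-1$ whenever $i<i'$. Taking $t=y_{b_{s+1}}$ in the definition of $N$ gives $N(y)\leq\Lambda(y)+2\phi$. By \eqref{near}, some $u^*\in\mathcal U$ therefore satisfies
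$$\Lambda(Y(u^*))\geq8\Delta-2\phi\geq\Delta.$$

Fix $u^*$, and condition on the unordered pairs $\{b_i,b_{2s+2-i}\}$. The terms of $\Lambda(Y(u^*))$ then have independent random signs. Since $\|Y(u^*)\|\ll\phi L^2$, Hoeffding's inequality shows that $\Lambda(Y(u^*))\geq\Delta$ with probability at most
$$\exp\Big(-\frac{\Delta^2}{4\|Y(u^*)\|^2}\Big)\leq\exp(-c_1\phi L^{-18})$$
for some $c_1>0$. We sum over $u^*$ using \eqref{grid}. The proportion of orderings that are not excluded is at most $\exp(-\frac12c_1\phi L^{-18})$, which is less than $\exp(-q^{1-\eps/2})$ for large $q$.
\end{proof}

\end{document}
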